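\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bV}{\mathbb{V}}

\title{Saturation for symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E46; Secondary 17B10, 20E42, 14L24}
\keywords{symmetric pair, branching rule, saturation, building, extremal weight vector}

\begin{document}
\maketitle

\begin{abstract}
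  Let $K$ be the fixed subgroup of an involution, or of any automorphism of finite order, of a simply connected simple complex group $G$.
  Suppose that the simple $K$-module of highest weight $N\nu$ occurs in the simple $G$-module of highest weight $N\lambda$ for some $N \geq 1$, and that $\lambda$ and $\nu$ have the same central character.
  We prove that this already happens for some $N \leq 6$, and for $N = 2$ if $(G,K)$ is a classical symmetric pair.
  The theorem extends to tensor products.
  There it lowers the saturation factor $k^2$ of Kapovich and Millson to $k$, and gives a new proof of the Knutson--Tao theorem.
\end{abstract}

\section{Introduction}
\subsection{Branching rules for symmetric pairs}
Berele's insertion \cite{Ber86} models the tensor product of a simple $\mathfrak{sp}_{2n}$-module with the vector representation.
Watanabe \cite{Wat25} identified it with the limit at $q = \infty$ of an isomorphism of modules over the $\imath$quantum group of type $A\mathrm{II}$.
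His proof rests on a branching rule for the pair $(\mathfrak{gl}_{2n},\mathfrak{sp}_{2n})$ \cite{Wat23}.
Other rules for this pair can be found in \cite{Sun86}, \cite{ScTo}, \cite{KuTo}, and a rule for the orthogonal pair in \cite{JaKw}.
Recently, Fei \cite{Fei26} obtained polyhedral formulas for the symplectic pair with $n \leq 5$ and for three exceptional pairs.

These results count multiplicities, but they do not readily tell when a multiplicity is nonzero.
The asymptotic form of this question has been answered for every connected reductive subgroup $K \subset G$.
The pairs $(\lambda,\nu)$ such that $V_K(N\nu)$ occurs in $V(N\lambda)$ for \emph{some} $N \geq 1$ are the lattice points of a polyhedral cone, whose inequalities are known \cite{BeSj00}, \cite{Res10}.
What remains is to decide how large $N$ has to be.

\subsection{The saturation problem}
Most work on this problem concerns the diagonal pair $G \subset G \times G$, that is, tensor products.
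Assume that the sum of the highest weights lies in the root lattice.
For $SL_n$, Knutson and Tao \cite{KnTa99} proved that $N = 1$ suffices (see also \cite{DeWe00}).
For a general simple group, Kapovich and Millson \cite{KaMi08}, building on \cite{KLM08}, proved that $N = k^2$ suffices, where $k$ is the least common multiple of the coefficients of the highest root.
The factor $2$ was then obtained for $Sp_{2n}$ and $SO_{2n+1}$ \cite{BeKu10}, for $SO_{2n}$ \cite{Sam12}, and for $Spin_{2n+1}$ \cite{HoSh15}.
For $Spin_{2n}$ of general rank and for $E_6$, $E_7$, $E_8$, the best factors that we know of are still $4$, $36$, $144$, $3600$.

Less is known for other symmetric pairs.
Pasquier and Ressayre \cite{PaRe13} established saturation for several individual pairs, among them $Sp_{2n} \subset SL_{2n}$ with $n \leq 5$.
We are not aware of an earlier saturation theorem that applies to all symmetric pairs.

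\subsection{Results}
Let $G$ be a simply connected simple group over $\mathbb{C}$, $\theta$ an automorphism of finite order, and $K := G^\theta$.
The subgroups arising in this way include all symmetric subgroups and all Levi subgroups.
Let $\delta$ be the diagram automorphism induced by $\theta$.
In \S\ref{subsect: notation} we attach to $\delta$ a set $\sM(\delta)$ of positive integers, with least common multiple $k$.
It always has the form $\{1,\dots,m_{\max}\}$.
In the following table, a left superscript gives the order of $\delta$.
\[
  \begin{array}{c|c|c|c|c|c}
    \text{type} & A_r & {}^2\!A_r,\, B_r,\, C_r,\, D_r,\, {}^2\!D_r & {}^3\!D_4,\, E_6,\, G_2 & {}^2\!E_6,\, E_7,\, F_4 & E_8 \\ \hline
    m_{\max} & 1 & 2 & 3 & 4 & 6 \\
    k & 1 & 2 & 6 & 12 & 60
  \end{array}
\]

Our main result (Theorem \ref{thm: saturation}) is the following.
\begin{quote}
  \emph{Suppose that $V_K(N\nu)$ occurs in $V(N\lambda)$ for some $N \geq 1$, and that $Z(G) \cap K$ acts on $V_K(\nu)$ and $V(\lambda)$ by the same character.
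  Then $V_K(m\nu)$ occurs in $V(m\lambda)$ for some $m \leq m_{\max}$, and $V_K(k\nu)$ occurs in $V(k\lambda)$.}
\end{quote}
In particular, the factor $2$ works for every classical symmetric pair.
For $SO_n \subset SL_n$ this is best possible.

The theorem is proved for arbitrary tensor products of simple $G$-modules and simple $K$-modules.
For $\theta = \mathrm{id}$, it replaces $k^2$ by $k$ in the theorem of Kapovich and Millson (Corollary \ref{cor: tensor}).
The four factors quoted above become $2$, $6$, $12$, $60$.
For type $A\mathrm{II}$, it yields a saturation theorem for the modules and recording tableaux of \cite{Wat23}, \cite{Wat25} (Corollary \ref{cor: aii}).

We do not settle the conjecture \cite{KaMi06} that the factor is $1$ for tensor products in types $D$ and $E$.
Nor do we decide whether it is $1$ for $Sp_{2n} \subset SL_{2n}$.

\subsection{Method}
A semistable tuple of flags defines a self-map of a building, namely a composite of translations towards these flags.
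Kapovich, Leeb, and Millson \cite{KLM08}, \cite{KLM09} had the idea of looking for a fixed point of this map and moving it to a vertex.
We follow them in this, working on the cone over the Tits building with its addition of filtrations (see \cite{Cor20}).

We add three steps.
First, we compose the map with $\theta$, which keeps it simplicial and brings in $K$.
Second, we select a fixed point which is the only one in its $G$-orbit.
Third, we use Kumar's refinement of the PRV theorem \cite{Kum88} to turn this point into a nonzero eigenvalue of a matrix that depends polynomially on the flags.
The eigenvalue is rational by uniqueness, and integral because it is an eigenvalue.
Hence it is a regular invariant.
This last step replaces the path model of \cite{KaMi08}, which was the source of the second factor $k$.

\subsection{Organization}
Section \ref{sect: building} introduces the building and its relation to extremal weight vectors.
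The fixed point is constructed in Section \ref{sect: fixed}, and the invariant in Section \ref{sect: invariant}.
In Section \ref{sect: app}, we deduce the saturation theorems and give examples concerning their sharpness.

\subsection{Notation}\label{subsect: notation}
We keep $G$, $\theta$, $K$ as above, and write $r$ for the rank of $G$ and $p$ for the order of $\theta$.
By \cite[Theorem 7.5]{Ste68}, an automorphism of finite order of a complex linear algebraic group preserves a Borel subgroup and a maximal torus in it.
Fix such a pair $T \subset B$ in $G$.
The group $K$ is connected and reductive, with maximal torus $T_K := T^\theta$ and Borel subgroup $B_K := B^\theta$ \cite[\S 8]{Ste68}.

Let $X$, $X^+$, $Q$, $W$ denote the weight lattice, the dominant weights, the root lattice, and the Weyl group of $G$.
Let $\varpi_1,\dots,\varpi_r$ be the fundamental weights.
Define $\delta\lambda := \lambda \circ \theta^{-1}$ for $\lambda \in X$.
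The weight lattice of $K$ is $X_K = X/(1-\delta)X$, and $X_K^+$ denotes its dominant part.
The simple modules of $G$ and $K$ are written $V(\lambda)$ and $V_K(\nu)$.
We equip $E := X \otimes \mathbb{R}$ with the Killing form $(\,,)$, and write $E^+$ for the closed dominant chamber.

Let $\sum_{i=1}^r m_i \alpha_i^\vee$ be the highest root of the dual root system.
Set $m_0 := 1$ and $\hat{I} := \{0,\dots,r\}$.
The automorphism $\delta$ permutes $\hat{I}$ and fixes $0$.
For a permutation $\pi$ of $\hat{I}$, set
\[
  \sM(\pi) := \Bigl\{ \sum_{i \in O} m_i \Bigm| O \text{ is an orbit of } \pi \Bigr\}.
\]

\section{The vectorial building}\label{sect: building}
In this section, we recall a space whose points are weighted flags, and triangulate it.
We then explain how the addition of its points is realized by maps between $G$-modules.

\subsection{Addition}
For $e \in E$, let $P_e$ be the parabolic subgroup generated by $T$ and the root subgroups $U_\alpha$ with $(e,\alpha) \geq 0$.

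\begin{defi}
  The \emph{vectorial building} $\cX$ is the quotient of $G \times E$ by the equivalence relation generated by
  \[
    (gu,e) \sim (g,e) \quad (u \in P_e), \qquad (g\dot{w},e) \sim (g,we) \quad (w \in W).
  \]
  The class of $(g,e)$ is written $ge$.
  The subsets $gE$ are the \emph{apartments}, and the subsets $gE^+$ are the \emph{chambers}.
\end{defi}

The space $E$ embeds in $\cX$, and the stabilizer of $e$ is $P_e$.
Every $x \in \cX$ is conjugate to a unique $\bar{x} \in E^+$, so its orbit $Gx$ is the flag variety $G/P_{\bar{x}}$.
We let $\theta$ act by $\theta(ge) := \theta(g)(\delta e)$.

The space $\cX$ is the Euclidean cone over the Tits building of $G$.
We use the following standard facts; see \cite[Chapter 4]{Cor20} and \cite[II.3.14, II.10A.4]{BrHa99}.

\begin{prop}\label{prop: building}
  \hfill
  \begin{enumerate}
    \item Any two chambers lie in a common apartment.
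    \item Two pairs of points of $E$ are $G$-conjugate if and only if they are $W$-conjugate.
    \item The Euclidean distances on the apartments define a metric $d$ for which $\cX$ is a complete $\mathrm{CAT}(0)$ space.
    In particular, geodesics are unique; they are the line segments in apartments.
  \end{enumerate}
\end{prop}

For $x,y \in \cX$ and $t \geq 0$, we can therefore define $|x|$, $(x,y)$, $tx$, and $x+y$ by computing in any apartment containing $x$ and $y$.
The sum is well defined because it is twice the midpoint of $x$ and $y$.
It is not associative, and we always bracket sums from the left.
All these operations are compatible with $G$ and $\theta$, and
\begin{align}\label{eq: norm}
  d(x,x+y) = |y|, \qquad |x+y|^2 = |x|^2 + 2(x,y) + |y|^2, \qquad d(tx,ty) = t\,d(x,y).
\end{align}

\begin{ex}
  For $G = SL_n$, a point of $\cX$ is a decreasing $\mathbb{R}$-filtration of $\mathbb{C}^n$ whose weights add up to $0$.
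  The sum is given by $(x+y)^{\geq c} = \sum_{a+b=c} x^{\geq a} \cap y^{\geq b}$.
\end{ex}

\begin{lem}\label{lem: lipschitz}
  Let $\xi \in \cX$.
  The map $x \mapsto x+\xi$ is $1$-Lipschitz, and the function $x \mapsto (x,\xi)$ is $|\xi|$-Lipschitz.
\end{lem}
\begin{proof}
  A segment can be cut into finitely many pieces, each lying in a chamber.
  Each piece lies in an apartment together with $\xi$, and there both assertions are clear.
\end{proof}

Define the \emph{height} $h : \cX \to \mathbb{R}_{\geq 0}$ to be the $G$-invariant function such that
\[
  h(e) = \sum_{\alpha > 0} |\langle e,\alpha^\vee \rangle| \quad \text{ for all } e \in E.
\]
It is linear on each chamber.

\begin{lem}\label{lem: height}
  Let $x \neq y$ be points in the same $G$-orbit, and $z$ their midpoint.
  Then $h(z) < h(x)$.
\end{lem}
\begin{proof}
  We may assume that $x,y \in E$ and $z \in E^+$.
  We have $2h(z) \leq h(x)+h(y) = 2h(x)$, with equality only if no coroot takes strictly opposite signs at $x$ and $y$.
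  In that case $x$ and $y$ are both dominant, because $z$ is.
  Being conjugate, they would be equal.
\end{proof}

\subsection{Alcoves}\label{subsect: alcove}
The hyperplanes $\langle \cdot,\alpha^\vee \rangle = n$, for roots $\alpha$ and $n \in \mathbb{Z}$, triangulate $E$.
The group $W \ltimes Q$ acts on this triangulation, with fundamental domain the alcove whose vertices are
\[
  v_0 := 0, \qquad v_i := \varpi_i/m_i \quad (1 \leq i \leq r).
\]
A vertex has \emph{type} $i \in \hat{I}$ if it is conjugate to $v_i$ under $W \ltimes Q$.
The vertices of a simplex have distinct types, and a vertex of type $i$ has order $m_i$ in $E/X$.

Translation by $\mu \in X$ preserves the triangulation and induces a permutation $\tau_\mu$ of the types.
The map $\mu \mapsto \tau_\mu$ is a homomorphism which is trivial on $Q$, and $\delta \tau_\mu \delta^{-1} = \tau_{\delta\mu}$.
Both $\tau_\mu$ and $\delta$ preserve the numbers $m_i$, since they preserve orders in $E/X$.

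The $G$-translates of the simplices of $E$ triangulate $\cX$, and types remain well defined.
Every simplex lies in a chamber.
We say that $x \in \cX$ is \emph{integral} if $\bar{x} \in X$.

\begin{lem}\label{lem: simplicial}
  Let $\xi \in \cX$ be integral.
  The map $x \mapsto x+\xi$ sends each simplex isometrically onto a simplex, and changes types by $\tau_{\bar{\xi}}$.
  The same holds for $\theta$, which changes types by $\delta$.
\end{lem}
\begin{proof}
  A simplex and $\xi$ lie in a common apartment.
  There the first map is the translation by an element of $W\bar{\xi} \subset \bar{\xi}+Q$.
  The assertion on $\theta$ follows from its definition.
\end{proof}

For a vertex $v$, let $a_v : \cX \to [0,1]$ be the barycentric coordinate at $v$.
It is affine on each simplex, and all alcoves are isometric.
By cutting segments into pieces as before, we find a constant $L$ such that every $a_v$ is $L$-Lipschitz.
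The \emph{support} of $x$ is the simplex spanned by the vertices $v$ with $a_v(x) > 0$.

\subsection{Extremal weight vectors}
To an integral point $x = g\gamma$, where $\gamma \in X^+$, we attach the line
\[
  \ell_x := g\,V(\gamma)_\gamma \subset V(\gamma).
\]
For $e \in X$, the line $\ell_e$ is the weight space of weight $e$ in $V(\bar{e})$.
For $m \geq 1$, we identify $\ell_{mx}$ with $\ell_x^{\otimes m}$ through a fixed embedding $V(m\gamma) \subset V(\gamma)^{\otimes m}$.

We need Kostant's strengthening of the PRV conjecture, proved by Kumar.

\begin{thm}[{\cite{Kum88}}]\label{thm: kumar}
  Let $\gamma,\mu \in X^+$ and $w \in W$.
  The submodule of $V(\gamma) \otimes V(\mu)$ generated by $\ell_\gamma \otimes \ell_{w\mu}$ contains $V(\overline{\gamma+w\mu})$ with multiplicity one.
\end{thm}

\begin{prop}\label{prop: prv map}
  Let $\cO$ be a $G$-orbit of pairs $(x,\xi)$ of integral points.
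  There exists a $G$-module homomorphism
  \[
    \Pi_\cO : V(\bar{x}) \otimes V(\bar{\xi}) \to V(\overline{x+\xi})
  \]
  such that $\Pi_\cO(\ell_x \otimes \ell_\xi) = \ell_{x+\xi}$ for all $(x,\xi) \in \cO$.
\end{prop}
\begin{proof}
  The orbit contains a pair $(\gamma,w\mu)$ as in Theorem \ref{thm: kumar}.
  Project the submodule in that theorem onto $V(\overline{\gamma+w\mu})$, and extend the projection to the tensor product by complete reducibility.
  The projection cannot kill the generating line $\ell_\gamma \otimes \ell_{w\mu}$.
  The image of this line has weight $\gamma+w\mu$, so it equals $\ell_{\gamma+w\mu}$.
  The assertion for the other pairs in $\cO$ follows by equivariance.
\end{proof}

For each $\gamma \in X^+$, we also fix a linear isomorphism $\Theta : V(\gamma) \to V(\delta\gamma)$ with $\Theta g = \theta(g) \Theta$ for all $g \in G$.
It is $K$-linear, and $\Theta(\ell_x) = \ell_{\theta x}$.

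\section{Fixed points}\label{sect: fixed}
In this section, we attach a self-map of $\cX$ to each tuple of flags, and find a distinguished fixed point when the tuple is semistable for $K$.

We fix $\lambda_1,\dots,\lambda_s \in X^+$ here and in Section \ref{sect: invariant}, and set
\[
  \pi := \delta\,\tau_{\lambda_1+\cdots+\lambda_s}.
\]

\subsection{Semistable configurations}
\begin{defi}\label{def: semistable}
  A \emph{configuration} is a tuple $\bxi = (\xi_1,\dots,\xi_s)$ with $\xi_i \in G\lambda_i \subset \cX$.
  It is \emph{semistable} if, for some $N \geq 1$, there is a $K$-invariant linear form on $\bigotimes_i V(N\lambda_i)$ which is nonzero on $\bigotimes_i \ell_{N\xi_i}$.
\end{defi}

The next lemma is the easy direction of the Hilbert--Mumford criterion.

\begin{lem}\label{lem: hm}
  If $\bxi$ is semistable, then $\sum_i (y,\xi_i) \leq 0$ for every $y \in \cX$ fixed by $\theta$.
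\end{lem}
\begin{proof}
  The stabilizer $P_y$ of $y$ is $\theta$-stable, so it contains a $\theta$-stable maximal torus $T'$.
  The apartment of $T'$ contains $y$.
  The Killing form identifies it, compatibly with $\theta$, with the real span of the cocharacters of $T'$.
  By continuity and homogeneity, we may assume that $y$ is a $\theta$-fixed cocharacter, that is, a cocharacter of $K$.

  By the Bruhat decomposition, we can write $\xi_i = u_i \mu_i$ with $u_i \in P_y$ and $\mu_i$ in the apartment of $T'$.
  The cocharacter $y$ has weight $N(y,\mu_i) = N(y,\xi_i)$ on $\ell_{N\mu_i}$, and elements of $P_y$ do not lower $y$-weights.
  Hence $\bigotimes_i \ell_{N\xi_i}$ lies in the sum of the weight spaces of weight at least $N \sum_i (y,\xi_i)$.
  A $K$-invariant form vanishes on all weight spaces of positive weight, and the assertion follows.
\end{proof}

\begin{defi}
  For a configuration $\bxi$, define $\Psi = \Psi_{\bxi} : \cX \to \cX$ by
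  \[
    \Psi(x) := \theta(x+\xi_1+\cdots+\xi_s).
  \]
\end{defi}

By Lemmas \ref{lem: lipschitz} and \ref{lem: simplicial}, the map $\Psi$ is $1$-Lipschitz, sends each simplex isometrically onto a simplex, and changes types by $\pi$.

\subsection{Existence}
For the rest of this section, $\bxi$ is semistable.

\begin{lem}\label{lem: approx}
  We have $\inf_{x \in \cX} d(x,\Psi(x)) = 0$.
\end{lem}
\begin{proof}
  Let $0 < t < 1$.
  The map $x \mapsto t\Psi(x)$ is a contraction of a complete metric space, so it has a fixed point $x$.
  Set
  \[
    R := \sum_i |\xi_i|, \qquad l := |\Psi(x)|, \qquad x_0 := x, \qquad x_i := x_{i-1}+\xi_i.
  \]
  Then $|x| = tl$, $|x_s| = l$, and $d(x,x_i) \leq R$ for all $i$.
  Consequently,
  \[
    d(x,\Psi(x)) = (1-t)l = |x_s|-|x| \leq R.
  \]
  Also $d(\theta x,\Psi(x)) = d(x,x_s) \leq R$.
  Hence $d(x,\theta x) \leq 2R$, and the $\theta$-orbit of $x$ has diameter at most $2pR$.
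  Its circumcenter $y$ \cite[II.2.7]{BrHa99} is fixed by $\theta$ and satisfies $d(x,y) \leq 2pR$.

  Now $d(x_{i-1},y) \leq (2p+1)R$.
  By equation \eqref{eq: norm} and Lemmas \ref{lem: lipschitz} and \ref{lem: hm}, we obtain
  \begin{align*}
    (1-t^2)l^2 = |x_s|^2-|x_0|^2
    &= \sum_i \bigl( 2(x_{i-1},\xi_i) + |\xi_i|^2 \bigr) \\
    &\leq 2\sum_i (y,\xi_i) + (4p+3)R^2 \leq (4p+3)R^2.
  \end{align*}
  Therefore $d(x,\Psi(x))^2 = (1-t)^2 l^2 \leq (1-t)(4p+3)R^2$, which tends to $0$ as $t \to 1$.
\end{proof}

\begin{defi}
  A \emph{cycle} is a set of vertices of one simplex which $\Psi$ permutes cyclically.
  Its barycenter is called a \emph{cycle point}.
\end{defi}

Since $\Psi$ is affine on simplices, every cycle point is fixed by $\Psi$.

\begin{prop}\label{prop: cycle}
  A cycle exists.
\end{prop}
\begin{proof}
  By Lemma \ref{lem: approx}, we can choose $x$ with $L\,d(x,\Psi(x)) < (r+1)^{-2}$.
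  Let $\sigma$ be the support of $x$.
  For each vertex $v$ of $\sigma$, we have $a_{\Psi(v)}(\Psi(x)) = a_v(x)$, and hence
  \[
    a_{\Psi(v)}(x) > a_v(x) - (r+1)^{-2}.
  \]
  The simplex $\sigma$ has at most $r+1$ vertices, so one of them, say $v$, satisfies $a_v(x) \geq (r+1)^{-1}$.
  By induction on $j$, we get
  \[
    a_{\Psi^j(v)}(x) > \frac{1}{r+1} - \frac{j}{(r+1)^2} \geq 0 \quad \text{ for } 1 \leq j \leq r+1.
  \]
  Thus $v,\Psi(v),\dots,\Psi^{r+1}(v)$ are all vertices of $\sigma$.
  Two of them coincide, and this gives a cycle.
\end{proof}

\subsection{Uniqueness in an orbit}
\begin{lem}\label{lem: denominator}
  If $x$ is a cycle point, then $mx$ is integral for some $m \in \sM(\pi)$.
\end{lem}
\begin{proof}
  The vertices in the cycle have distinct types, so these types form an orbit $O$ of $\pi$.
  The numbers $m_i$ with $i \in O$ have a common value $m'$.
  Set $m := |O|\,m' \in \sM(\pi)$.
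  We may compute in $E$, where $mx$ is the sum of the elements $m'v$ for $v$ in the cycle.
  Each of them lies in $X$.
\end{proof}

\begin{prop}\label{prop: unique}
  There exist $x \in \cX$ and $m \in \sM(\pi)$ such that $mx$ is integral and $x$ is the only fixed point of $\Psi$ in $Gx$.
\end{prop}
\begin{proof}
  By Lemma \ref{lem: denominator}, the heights of the cycle points lie in $\frac{1}{D}\mathbb{Z}_{\geq 0}$ for some integer $D$.
  By Proposition \ref{prop: cycle}, we can thus choose a cycle point $x$ of least height.

  We claim that $h(z) \geq h(x)$ for every fixed point $z$.
  Indeed, $\Psi$ maps the support of $z$ onto itself, and permutes its vertices while preserving the barycentric coordinates of $z$.
  So $z$ is a convex combination of cycle points in this simplex.
  The claim follows because $h$ is affine on the simplex.

  Suppose that $y \neq x$ is a fixed point in $Gx$, and let $z$ be the midpoint of $x$ and $y$.
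  As $\Psi$ is $1$-Lipschitz, the point $\Psi(z)$ is within distance $d(x,y)/2$ of both $x$ and $y$.
  Uniqueness of geodesics gives $\Psi(z) = z$.
  But $h(z) < h(x)$ by Lemma \ref{lem: height}, contrary to the claim.
\end{proof}

\section{Invariant sections}\label{sect: invariant}
In this section, we let the configuration vary in a family and turn the fixed point into an invariant.

Let $Y$ be an irreducible normal variety with an action of $K$, and let
\[
  Y \to G\lambda_1 \times \cdots \times G\lambda_s; \quad y \mapsto \bxi(y) = (\xi_1(y),\dots,\xi_s(y))
\]
be a $K$-equivariant morphism.
Let $\cL$ be the $K$-equivariant line bundle on $Y$ with fibers
\[
  \cL_y := (\ell_{\xi_1(y)} \otimes \cdots \otimes \ell_{\xi_s(y)})^*.
\]
We assume that $\bxi(y)$ is semistable for at least one $y \in Y$.
Such points then form a dense open subset.

\subsection{A rational family of polygons}
\begin{defi}
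  A \emph{polygon type} is a tuple $\mathbf{d} = (m,\cO_1,\dots,\cO_s)$ consisting of $m \in \sM(\pi)$ and $G$-orbits $\cO_i$ of pairs of integral points.
  A \emph{polygon} of type $\mathbf{d}$ over $y \in Y$ is a sequence $(x_0,\dots,x_s)$ in $\cX$ such that
  \[
    (x_{i-1},m\xi_i(y)) \in \cO_i, \qquad x_i = x_{i-1}+m\xi_i(y) \quad (1 \leq i \leq s), \qquad \theta x_s = x_0.
  \]
\end{defi}

A polygon is determined by $y$ and $x_0$.
The weights $\gamma_i := \bar{x}_i$ depend only on $\mathbf{d}$, and $\delta\gamma_s = \gamma_0$.

\begin{prop}\label{prop: rational}
  There exist a polygon type $\mathbf{d}$ and a dense open subset $U \subset Y$ with the following properties.
  \begin{enumerate}
    \item Over each $y \in U$, there is exactly one polygon of type $\mathbf{d}$.
    \item Its initial point $x_0(y)$ defines a morphism $U \to G\gamma_0$.
  \end{enumerate}
\end{prop}
\begin{proof}
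  Fix a polygon type $\mathbf{d}$.
  Each $\cO_i$ is a locally closed subvariety of a product of two flag varieties.
  On it, addition is a $G$-equivariant map of homogeneous spaces, hence a morphism.
  Therefore the pairs $(y,x_0)$ which define a polygon of type $\mathbf{d}$ form a locally closed subset $\Gamma_{\mathbf{d}} \subset Y \times G\gamma_0$.
  Let $Y_{\mathbf{d}}$ be the set of points of $Y$ over which $\Gamma_{\mathbf{d}}$ has exactly one point.
  It is constructible by Chevalley's theorem.

  Suppose that $\bxi(y)$ is semistable, and take $x$ and $m$ as in Proposition \ref{prop: unique}.
  Since scaling commutes with addition and with $\theta$, the integral point $x_0 := mx$ is the only solution in its $G$-orbit of
  \[
    \theta(x_0+m\xi_1(y)+\cdots+m\xi_s(y)) = x_0.
  \]
  The partial sums are integral.
  Hence $y \in Y_{\mathbf{d}}$ for some $\mathbf{d}$.

  There are only countably many polygon types, and $\mathbb{C}$ is uncountable.
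  So one of the sets $Y_{\mathbf{d}}$ is dense, and it contains a dense open subset $U$.
  Over $U$, the projection $\Gamma_{\mathbf{d}} \to Y$ is bijective.
  In characteristic zero, its inverse becomes a morphism after we shrink $U$.
\end{proof}

\subsection{The eigenvalue}
\begin{thm}\label{thm: section}
  Under the assumptions of this section, we have $H^0(Y,\cL^{\otimes m})^K \neq 0$ for some $m \in \sM(\pi)$.
\end{thm}
\begin{proof}
  Take $\mathbf{d} = (m,\cO_1,\dots,\cO_s)$ and $U$ as in Proposition \ref{prop: rational}.
  Proposition \ref{prop: prv map} provides $G$-module homomorphisms
  \[
    \Pi_i := \Pi_{\cO_i} : V(\gamma_{i-1}) \otimes V(m\lambda_i) \to V(\gamma_i).
  \]
  Define a $K$-linear map $\bigotimes_i V(m\lambda_i) \to \operatorname{End} V(\gamma_0)$ by
  \[
    u_1 \otimes \cdots \otimes u_s \mapsto \Theta \circ \Pi_s(\,\cdot \otimes u_s) \circ \cdots \circ \Pi_1(\,\cdot \otimes u_1).
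  \]
  Restricting it to the lines $\bigotimes_i \ell_{m\xi_i(y)}$, we obtain a $K$-invariant section
  \[
    A \in H^0\bigl(Y,\operatorname{End} V(\gamma_0) \otimes \cL^{\otimes m}\bigr).
  \]
  Note that $A$ is regular on the whole of $Y$.

  Let $y \in U$, and let $(x_0,\dots,x_s)$ be the polygon of type $\mathbf{d}$ over $y$.
  If $u_i$ spans $\ell_{m\xi_i(y)}$, then $\Pi_i(\,\cdot \otimes u_i)$ maps $\ell_{x_{i-1}}$ onto $\ell_{x_i}$.
  Moreover, $\Theta$ maps $\ell_{x_s}$ onto $\ell_{\theta x_s} = \ell_{x_0}$.
  Hence $\ell_{x_0(y)}$ is an eigenline of $A(y)$, with a nonzero eigenvalue
  \[
    c(y) \in \cL_y^{\otimes m}.
  \]
  Since $x_0(y)$ depends regularly on $y \in U$, the section $c$ is regular on $U$.

  Consider an affine open subset $Y' \subset Y$ on which $\cL$ is trivial.
  There $A$ is a matrix with entries in $\mathbb{C}[Y']$, and the rational function $c$ is a root of the monic polynomial $\det(t-A) \in \mathbb{C}[Y'][t]$.
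  As $Y$ is normal, $c$ lies in $\mathbb{C}[Y']$.
  Thus $c$ extends to a nonzero global section of $\cL^{\otimes m}$.

  Finally, let $g \in K$.
  Since $g$ commutes with $\theta$ on $\cX$, it takes polygons over $y$ to polygons of the same type over $gy$.
  By uniqueness, $x_0(gy) = g\,x_0(y)$ whenever $y$ and $gy$ lie in $U$.
  Then $c(gy) = g\,c(y)$ for these $y$, and hence for all $y$.
  So $c$ is $K$-invariant.
\end{proof}

\begin{ex}
  Let $G = SL_2$, $\theta = \mathrm{id}$, $Y = (\mathbb{P}^1)^3$, and $\lambda_i = l_i \varpi_1$.
  Assume that the numbers
  \[
    l_{12} := \tfrac{1}{2}(l_1+l_2-l_3), \quad l_{23} := \tfrac{1}{2}(l_2+l_3-l_1), \quad l_{31} := \tfrac{1}{2}(l_3+l_1-l_2)
  \]
  are positive integers.
  The building is a union of half-lines indexed by $\mathbb{P}^1$.
  Over three distinct points $[u_1],[u_2],[u_3]$, we have the polygon whose vertices $x_0,x_1,x_2$ are the points $l_{31}\varpi_1$, $l_{12}\varpi_1$, $l_{23}\varpi_1$ on the half-lines $[u_3],[u_1],[u_2]$, respectively.
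  Up to a constant, the eigenvalue is the classical invariant
  \[
    \det(u_1,u_2)^{l_{12}} \det(u_2,u_3)^{l_{23}} \det(u_3,u_1)^{l_{31}}.
  \]
\end{ex}

\section{Applications}\label{sect: app}
In this section, we apply Theorem \ref{thm: section} to products of flag varieties of $G$ and $K$.

\subsection{The saturation theorem}
\begin{lem}\label{lem: lift}
  For each $\nu \in X_K^+$, there exists $\eta \in X$ such that $\eta|_{T_K} = \nu$ and $B_K \subset P_\eta$.
\end{lem}
\begin{proof}
  Identify $X_K \otimes \mathbb{R}$ with $E^\delta$ by orthogonal projection, and let $\rho \in E^\delta$ be the half-sum of the positive roots of $G$.
  For small $\epsilon > 0$, the element $\nu+\epsilon\rho$ is orthogonal to no root of $G$, and pairs positively with the positive roots of $K$.
  So $B' := P_{\nu+\epsilon\rho}$ is a $\theta$-stable Borel subgroup containing $B_K$, and $\nu \in E^\delta$ is dominant for $B'$.

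  The automorphism $\delta$ permutes the fundamental weights of $B'$.
  Choose one weight $\varpi'_O$ in each orbit $O$.
  Their images form a basis of $X_K$, so $\nu$ is the image of some $\eta = \sum_O c_O \varpi'_O$ with $c_O \in \mathbb{Z}$.
  The simple coroot dual to $\varpi'_O$ takes the value $c_O/|O|$ on $\nu$.
  Hence $c_O \geq 0$ for all $O$, and $P_\eta \supset B' \supset B_K$.
\end{proof}

\begin{thm}\label{thm: saturation}
  Let $\lambda_1,\dots,\lambda_a \in X^+$ and $\nu_1,\dots,\nu_b \in X_K^+$.
  For $N \geq 1$, set
  \[
    \bV_N := V(N\lambda_1) \otimes \cdots \otimes V(N\lambda_a) \otimes V_K(N\nu_1) \otimes \cdots \otimes V_K(N\nu_b).
  \]
  Suppose that $\bV_N^K \neq 0$ for some $N$.
  \begin{enumerate}
    \item\label{item: general} Let $\eta_j$ be a lift of $\nu_j$ as in Lemma \ref{lem: lift}, and set $\mu := \sum_i \lambda_i + \sum_j \eta_j$.
    Then there exists $m \in \sM(\delta\tau_\mu)$ such that $\bV_{m'}^K \neq 0$ for all positive multiples $m'$ of $m$.
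    \item\label{item: central} If $Z(G) \cap K$ acts trivially on $\bV_1$, then $\sM(\delta\tau_\mu) = \sM(\delta)$.
    In this case, $\bV_m^K \neq 0$ for some $m \leq m_{\max} \leq 6$, and $\bV_k^K \neq 0$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Let $Y := (G/B)^a \times (K/B_K)^b$, and map it to configurations by
  \[
    (g_1B,\dots,g_aB,\,g'_1B_K,\dots,g'_bB_K) \mapsto (g_1\lambda_1,\dots,g_a\lambda_a,\,g'_1\eta_1,\dots,g'_b\eta_b).
  \]
  The permutation $\pi$ for these configurations is $\delta\tau_\mu$, because $\bar{\eta}_j - \eta_j \in Q$.
  By the Borel--Weil theorem, $H^0(Y,\cL^{\otimes n}) = \bV_n^*$ for all $n \geq 1$.

  The line $\ell_{N\eta_j}$ is $B_K$-stable of weight $N\nu_j$.
  It therefore generates a copy of $V_K(N\nu_j)$ inside $V(N\bar{\eta}_j)$.
  In this way $\bV_N$ becomes a $K$-stable direct summand of
  \[
    \bigotimes_i V(N\lambda_i) \otimes \bigotimes_j V(N\bar{\eta}_j),
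  \]
  and it is spanned by the lines attached to the points of $Y$.
  A nonzero invariant form on $\bV_N$ extends to an invariant form on this tensor product, and it is nonzero on one of these lines.
  So $Y$ has a semistable point.
  Theorem \ref{thm: section} now gives a nonzero invariant section of $\cL^{\otimes m}$ for some $m \in \sM(\delta\tau_\mu)$.
  Its powers are nonzero too, which proves \eqref{item: general}.

  The character group of $Z(G) \cap K = Z(G)^\theta$ is $X/(Q+(1-\delta)X)$, and $Z(G) \cap K$ acts on $\bV_1$ through the class of $\mu$.
  Under the assumption of \eqref{item: central}, we can thus write $\mu \equiv \mu' - \delta\mu' \pmod{Q}$ with $\mu' \in X$.
  Then
  \[
    \delta\tau_\mu = \tau_{\delta\mu'}\,\delta\,\tau_{\delta\mu'}^{-1}.
  \]
  Since $\tau_{\delta\mu'}$ preserves the numbers $m_i$, we get $\sM(\delta\tau_\mu) = \sM(\delta)$.
  The values of $m_{\max}$ and $k$ are read off from the coefficients of the highest roots.
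\end{proof}

The statement in the introduction is the case $a = b = 1$, with $V_K(\nu_1) = V_K(\nu)^*$.

\begin{rem}
  A symmetric pair with $G$ simply connected and semisimple is a product of pairs with $G$ simple and of diagonal pairs.
  The latter are covered by the case $\theta = \mathrm{id}$.
  Hence $60$ is a saturation factor for all such pairs, and $2$ is one if all simple factors are classical.
  In the classical case, given the condition on central characters, $V_K(2\nu)$ occurs in $V(2\lambda)$ if and only if $(\lambda,\nu)$ satisfies the inequalities of \cite{BeSj00}.
\end{rem}

\subsection{Tensor products}
Let $\theta = \mathrm{id}$.
Then $\sM(\delta) = \{m_0,\dots,m_r\}$, and $k$ is the integer that appears in \cite{KaMi08}.

\begin{cor}\label{cor: tensor}
  Let $\lambda_1,\dots,\lambda_a \in X^+$ satisfy $\sum_i \lambda_i \in Q$, and suppose that $\bigotimes_i V(N\lambda_i)$ has a nonzero $G$-invariant for some $N \geq 1$.
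  Then $\bigotimes_i V(m\lambda_i)$ has one for some $m \in \{m_0,\dots,m_r\}$, and also for $m = k$.
\end{cor}
\begin{proof}
  This is Theorem \ref{thm: saturation} with $b = 0$.
\end{proof}

For $SL_n$, all the $m_i$ equal $1$, and we recover the theorem of Knutson and Tao.

\subsection{Type $A\mathrm{II}$}
Let $\mathbf{U}^\imath \subset U_q(\mathfrak{gl}_{2n})$ be the $\imath$quantum group of type $A\mathrm{II}$.
Write $V_q(\lambda)$ for the simple $U_q(\mathfrak{gl}_{2n})$-module attached to a partition $\lambda$ with at most $2n$ parts.
Write $V^\imath(\nu)$ for the simple $\mathbf{U}^\imath$-module attached to a partition $\nu$ with at most $n$ parts.
Each $V_q(\lambda)$ is a direct sum of modules $V^\imath(\nu)$, with multiplicities counted by the sets $\mathrm{Rec}_{2n}(\lambda/\nu)$ of recording tableaux, and $V^\imath(\nu)$ embeds in $V_q(\nu)$ \cite{Wat23}, \cite[\S\S 5.2--5.3]{Wat25}.

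\begin{cor}\label{cor: aii}
  Let $\lambda$, $\nu$, $\kappa$ be partitions with at most $2n$, $n$, $n$ parts, and let $N \geq 1$.
  \begin{enumerate}
    \item If $V^\imath(N\kappa)$ occurs in $V^\imath(N\nu) \otimes V_q(N\lambda)$, then $V^\imath(2\kappa)$ occurs in $V^\imath(2\nu) \otimes V_q(2\lambda)$.
    \item If $\mathrm{Rec}_{2n}(N\lambda/N\nu) \neq \emptyset$, then $\mathrm{Rec}_{2n}(2\lambda/2\nu) \neq \emptyset$.
  \end{enumerate}
\end{cor}
\begin{proof}
  By the facts just recalled, all the modules involved are direct sums of modules $V^\imath(\cdot)$.
  They have the same characters as their classical counterparts, so the multiplicities are those for $Sp_{2n} \subset SL_{2n}$.
  For this pair $\hat{I} = \mathbb{Z}/2n$, all the $m_i$ equal $1$, the permutation $\delta$ is $i \mapsto -i$, and $\tau_\mu$ is a rotation.
  Hence $(\delta\tau_\mu)^2 = 1$ and $\sM(\delta\tau_\mu) \subseteq \{1,2\}$ for every $\mu$.
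  Both assertions now follow from Theorem \ref{thm: saturation} \eqref{item: general}.
\end{proof}

\subsection{Sharpness}
The following examples show that $m_{\max}$ cannot be lowered in types ${}^2\!A_r$ and ${}^3\!D_4$.

\begin{ex}
  Let $K = SO_n \subset G = SL_n$ with $n \geq 3$.
  The group $Z(G) \cap K \subseteq \{\pm 1\}$ acts trivially on $V(\varpi_2) = \Lambda^2 \mathbb{C}^n$, but this module has no nonzero $K$-invariant.
  On the other hand, the Gram determinant of two vectors is a nonzero invariant form on $V(2\varpi_2)$.
\end{ex}

\begin{ex}
  Let $G = Spin_8$, and let $\theta$ be the outer automorphism of order $3$ with $K \simeq PGL_3$.
  Here $Z(G) \cap K$ is trivial, and $V(\varpi_1)$ restricts to the adjoint representation $\mathfrak{sl}_3$.
  The module $V(N\varpi_1)$ is the space of harmonic polynomials of degree $N$ on $\mathfrak{sl}_3$.
  The invariant polynomials on $\mathfrak{sl}_3$ are freely generated in degrees $2$ and $3$, so
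  \[
    \sum_{N \geq 0} \dim V(N\varpi_1)^K\,t^N = \frac{1-t^2}{(1-t^2)(1-t^3)} = \frac{1}{1-t^3}.
  \]
  The first positive $N$ with a nonzero invariant is therefore $3$.
\end{ex}

\begin{thebibliography}{KLM09}
\bibitem[BeKu10]{BeKu10} P. Belkale and S. Kumar, Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups, J. Algebraic Geom. 19 (2010).
\bibitem[Ber86]{Ber86} A. Berele, A Schensted-type correspondence for the symplectic group, J. Combin. Theory Ser. A 43 (1986).
\bibitem[BeSj00]{BeSj00} A. Berenstein and R. Sjamaar, Coadjoint orbits, moment polytopes, and the Hilbert--Mumford criterion, J. Amer. Math. Soc. 13 (2000).
\bibitem[BrHa99]{BrHa99} M. Bridson and A. Haefliger, Metric Spaces of Non-Positive Curvature, Grundlehren Math. Wiss. 319, Springer, 1999.
\bibitem[Cor20]{Cor20} C. Cornut, Filtrations and buildings, Mem. Amer. Math. Soc. 266 (2020).
\bibitem[DeWe00]{DeWe00} H. Derksen and J. Weyman, Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients, J. Amer. Math. Soc. 13 (2000).
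\bibitem[Fei26]{Fei26} J. Fei, Symmetric branching via Laurent phenomenon algebras, arXiv:2609.32425.
\bibitem[HoSh15]{HoSh15} J. Hong and L. Shen, Tensor invariants, saturation problems, and Dynkin automorphisms, Adv. Math. 285 (2015).
\bibitem[JaKw]{JaKw} I.-S. Jang and J.-H. Kwon, Flagged Littlewood--Richardson tableaux and branching rule for classical groups, arXiv:1908.11041.
\bibitem[KLM08]{KLM08} M. Kapovich, B. Leeb, and J. Millson, The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra, Mem. Amer. Math. Soc. 192 (2008).
\bibitem[KLM09]{KLM09} M. Kapovich, B. Leeb, and J. Millson, Polygons in buildings and their refined side lengths, Geom. Funct. Anal. 19 (2009).
\bibitem[KaMi06]{KaMi06} M. Kapovich and J. Millson, Structure of the tensor product semigroup, Asian J. Math. 10 (2006).
\bibitem[KaMi08]{KaMi08} M. Kapovich and J. Millson, A path model for geodesics in Euclidean buildings and its applications to representation theory, Groups Geom. Dyn. 2 (2008).
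\bibitem[KnTa99]{KnTa99} A. Knutson and T. Tao, The honeycomb model of $GL_n(\mathbb{C})$ tensor products I: proof of the saturation conjecture, J. Amer. Math. Soc. 12 (1999).
\bibitem[Kum88]{Kum88} S. Kumar, Proof of the Parthasarathy--Ranga Rao--Varadarajan conjecture, Invent. Math. 93 (1988).
\bibitem[KuTo]{KuTo} V. Sathish Kumar and J. Torres, The branching models of Kwon and Sundaram via flagged hives, arXiv:2412.19721.
\bibitem[PaRe13]{PaRe13} B. Pasquier and N. Ressayre, The saturation property for branching rules---examples, Exp. Math. 22 (2013).
\bibitem[Res10]{Res10} N. Ressayre, Geometric invariant theory and the generalized eigenvalue problem, Invent. Math. 180 (2010).
\bibitem[Sam12]{Sam12} S. Sam, Symmetric quivers, invariant theory, and saturation theorems for the classical groups, Adv. Math. 229 (2012).
\bibitem[ScTo]{ScTo} B. Schumann and J. Torres, A non-Levi branching rule in terms of Littelmann paths, arXiv:1607.08225.
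\bibitem[Ste68]{Ste68} R. Steinberg, Endomorphisms of linear algebraic groups, Mem. Amer. Math. Soc. 80 (1968).
\bibitem[Sun86]{Sun86} S. Sundaram, On the combinatorics of representations of $Sp(2n,\mathbb{C})$, Ph.D. thesis, MIT, 1986.
\bibitem[Wat23]{Wat23} H. Watanabe, Symplectic tableaux and quantum symmetric pairs, preprint version, 2023.
\bibitem[Wat25]{Wat25} H. Watanabe, Berele row-insertion and quantum symmetric pairs, arXiv:2509.00853.
\end{thebibliography}

\end{document}
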